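# Valence-bond locking in random singlet phases

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a random singlet phase the valence bonds are expected to fluctuate on short length scales and to lock, on long ones, into the pattern found by the real space renormalization group. We prove this in two cases. The first is the critical transverse-field Ising chain with disorder of any strength. The second is the spin-1/2 Heisenberg chain, together with all chains of non-Abelian anyons in the same family, when the logarithm of the couplings has a Lévy tail of index less than one. In both cases the number of bonds leaving a block of $L$ sites differs from its renormalization group value by an amount whose mean square is bounded uniformly in $L$. The valence-bond fluctuations converge to a finite limit, with corrections bounded by a power of $1/L$. For the Ising chain the mean number of bonds leaving the block is $\frac13\ln L+O(1)$.

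## I. Introduction

A singlet ground state of an antiferromagnetic chain can be written as a superposition of valence-bond states with positive amplitudes. In a uniform critical chain these bonds resonate on every length scale. Both the mean and the variance of the number $n_L$ of bonds leaving a block of $L$ sites then grow as $\ln L$ [1].

For random chains the real space renormalization group (RSRG) of Ma, Dasgupta, Hu and Fisher [2,3] predicts that a single valence-bond state dominates at long distances. The prediction extends to chains of non-Abelian anyons [4], and Refael and Moore [5] showed that it gives $\overline{n_L}\simeq\frac13\ln L$. The RSRG is perturbative, however, and it makes errors whenever neighboring couplings are comparable. Such coincidences occur on all scales.

Tran and Bonesteel [6] proposed the variance of $n_L$ as a direct test of the prediction. Using valence-bond Monte Carlo (VBMC) [7] on chains of 1024 sites, they found that this variance saturates in random Heisenberg, golden and Ising chains. Other simulations support the coefficient $\frac13$ [8], while Shu *et al.* [9] found logarithmic corrections to the spin correlations which the RSRG misses.

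Little of this picture has been proved. For the Ising chain, free fermions relate the gap and the surface magnetization to a random walk [10], but they do not directly give the distribution of $n_L$. Collin, Giacomin and Hu [11] proved that the domain walls of the *classical* random-field Ising chain follow the RSRG pattern. Lévy disorder of index greater than one was studied for quantum Ising models by Karevski *et al.* [12]. We know of no earlier proof that the valence-bond fluctuations saturate in a random singlet phase, or that a Heisenberg chain with independent random couplings has a random singlet ground state.

Here we give such proofs. Section II defines the models and states the results, and Sec. III reviews the loop representation. In Sec. IV we bound crossing probabilities for arbitrary couplings, and in Sec. V we collect the properties of the disorder that are needed. These are combined in Sec. VI to show that the bonds lock. Sections VII and VIII treat the entanglement and the fluctuations. Section IX gives a scaling argument for the crossover length, and Sec. X describes what remains open.

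## II. Model Hamiltonians and random singlet states

We consider the open chain on the sites $-N+1,\dots,N$ with Hamiltonian
$$
H=-\sum_x J_x\Pi_x . \tag{1}
$$
The singlet projector $\Pi_x$ acts on non-crossing valence-bond states. It acts as the identity if $x$ and $x+1$ share a bond. Otherwise it joins these two sites, joins their former partners, and multiplies the state by $1/d$. We allow any $d\ge1$. The values $d=2\cos\frac{\pi}{k+2}$ give the anyon chains, among them the Ising chain ($k=2$), the golden chain ($k=3$) and the Heisenberg chain ($k\to\infty$).

Projection from any valence-bond state gives the ground state $\sum_\alpha w(\alpha)|\alpha\rangle$, with $w>0$. As in VBMC, angle brackets denote the average with probabilities proportional to $w(\alpha)$. An overbar denotes the disorder average. For the block $1,\dots,L$, the valence-bond fluctuations of Ref. [6] are
$$
\sigma_L^2=\overline{\langle n_L^2\rangle-\langle n_L\rangle^2}. \tag{2}
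$$

The couplings are independent and have a common distribution without atoms. We take them to be bounded and choose units in which $0<J_x<1$. With $\zeta_x=-\ln J_x$, we treat two cases.

*Case 1.* $d=\sqrt2$, and $\overline{e^{a\zeta}}<\infty$ for some $a>0$. After rescaling, this includes the flat distribution on $[1-u,1+u]$ used in Ref. [6], for every $0<u\le1$.

*Case 2.* $d\ge1$ is arbitrary, and $z^\mu\,\mathrm{Prob}(\zeta>z)$ tends to a positive constant as $z\to\infty$, for some $0<\mu<1$. The constant may be arbitrarily small, so a small concentration of such couplings in a nearly uniform chain is enough.

The RSRG is conveniently described by the random walk
$$
V(x+1)-V(x)=(-1)^x\zeta_x . \tag{3}
$$
A site $s$ is a $\Gamma$-maximum if, on both sides of $s$, $V$ falls by at least $\Gamma$ before it exceeds $V(s)$. The $\Gamma$-minima are defined in the same way, and the two kinds alternate [13]. Every site is an extremum for $\Gamma=0$. As $\Gamma$ increases, two neighboring extrema disappear together when $\Gamma$ passes the difference of their values. This is the decimation rule $\tilde J=J_1J_3/J_2$. We call each such pair an *RSRG bond*, and write $n_L^{\rm RG}$ for the number of RSRG bonds leaving the block.

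Our results are as follows. In both cases the distribution of the bonds has a limit as $N\to\infty$, for almost every choice of couplings. In this limit, for all $L$,
$$
\overline{\big\langle (n_L-n_L^{\rm RG})^2\big\rangle}\le C, \tag{4}
$$
$$
\big|\sigma_L^2-\sigma_\infty^2\big|\le CL^{-c},\qquad \sigma_\infty^2<\infty . \tag{5}
$$
The number of bonds leaving the block nevertheless diverges:
$$
\overline{\langle n_L\rangle}=\tfrac13\ln L+O(1)\ \ \text{(case 1)},\qquad
\overline{\langle n_L\rangle}\ge c\ln L-C\ \ \text{(case 2)}. \tag{6}
$$
Here and below $c$ and $C$ are positive constants, which may depend on $d$ and on the distribution of the couplings.

We will call an interval $I=[a,b]$ a *segment* if $V$ takes its largest and smallest values on $I$ at the two ends. Its *height* is $h=|V(b)-V(a)|$. Its *roughness* $\rho$ is the largest amount by which $V$ moves against its overall direction within $I$. The interval between consecutive $\Gamma$-extrema is a segment with $h\ge\Gamma>\rho$, which we call a $\Gamma$-segment. A decimation merges three segments into one, whose roughness is the height of the middle one. We call the two outer ones its *children*.

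## III. Loop representation

We use the loop representation of Aizenman and Nachtergaele [14]. Expand $e^{-\beta H}$ acting on a valence-bond state. Draw imaginary time as a depth $0\le t\le\beta$, with the sampled state at the top, $t=0$. Each factor $\Pi_x$ becomes a *bar*, which joins the world lines of $x$ and $x+1$ just above it and again just below it.

The bars on bond $x$ are Poisson distributed with density $J_x/d$, and each closed loop contributes a further weight $d$. The open curves end at the top and are the valence bonds. As $\beta\to\infty$ their distribution becomes the one defining $\langle\cdot\rangle$. All our bounds are uniform for large $\beta$.

Call the strip between the world lines $x$ and $x+1$ *column* $x$, and color the columns by their parity. A bar on bond $x$ cuts column $x$ and forms a bridge between columns $x-1$ and $x+1$. The curves are the boundaries between the two colors. Hence *a valence bond never crosses a path of one color*.

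Counting loops gives the density for adding a bar when all other bars are fixed. In terms of the two points that the bar would bridge, this density is
$$
\begin{cases}
J_x & \text{if they are already connected,}\\
J_x/d & \text{if they are not, but both are connected to the top,}\\
J_x/d^2&\text{otherwise.}
\end{cases}\tag{7}
$$

Fix a color. Call a configuration larger if it has more bridges and fewer cuts for that color. For $d\ge1$, Eq. (7) shows that a larger configuration has a larger density of bridges and a smaller density of cuts. We use the standard comparison theorem for such measures [14,15]. If one measure has the larger bridge density and the smaller cut density whenever its configuration is the larger one, then it gives the larger probability to every increasing event.

A segment $I=[a,b]$ has an even number $n=2m$ of sites. Its columns are $a,\dots,b-1$. We give it the color of its two end columns, and paths in $I$ will always have this color. The *free* measure in a box $I\times[s,t]$ is obtained by giving the other color to the whole boundary of the box. By the comparison theorem, the free probability of an increasing event is a lower bound for its true probability, *conditioned on anything outside the box*. Lower bounds for disjoint boxes can therefore be used as if the boxes were independent, even when their colors differ.

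For $d=\sqrt2$ the free measure is the random-cluster representation [15] of
$$
H_I=-\tfrac12\sum_{i=1}^m f_iX_i-\tfrac12\sum_{i=1}^{m-1}g_iZ_iZ_{i+1}, \tag{8}
$$
where $X_i$ and $Z_i$ are Pauli matrices, $f_i=J_{a+2i-2}$ and $g_i=J_{a+2i-1}$. The state at both ends of the time interval is $|+\rangle$, in which every $X_i=1$. Two-point functions of $Z$ are connection probabilities.

For other $d$, all the densities (7) lie between $J_x/d^2$ and $J_x$. We then use (8) with $f_i$ doubled and $g_i$ divided by $d^2$. Its cut densities are at least $J_x$ and its bridge densities are at most $J_x/d^2$, so it again gives lower bounds. This modification changes any alternating sum of the $\zeta_x$ in $I$ by at most $E$, where
$$
E=0\ \ (d=\sqrt2),\qquad E=n\ln(2d^2)\ \ \text{(otherwise)}. \tag{9}
$$

## IV. Crossing probabilities

Let $I=[a,b]$ be a segment with $n$ sites, height $h$ and roughness $\rho$. Put
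$$
\tau=n^3e^{\rho+2E},\qquad p=\frac{e^{-2E}}{2n},\qquad S_y=\sum_{x\in I}e^{-|V(x)-V(y)|}.
$$
The following four bounds hold for arbitrary couplings.

**(C1)** The points at depth $t$ in columns $a$ and $b-1$ are connected within $I\times[t-\tau,t+\tau]$ with probability at least $p$.

**(C2)** For $0<s<t$, the probability that $I\times[s,t]$ has no vertical crossing is at most $4te^{E-h}+2(1-p)^{\lfloor s/2\tau\rfloor}$.

**(C3)** The probability that $I\times[0,t]$ has no vertical crossing is at most $2^nte^{E-h}$.

**(C4)** For $d=\sqrt2$, the box $I\times[0,t]$ has a vertical crossing with probability at least $\exp(-te^{-h})/(S_aS_b)^2$.

By Sec. III it is enough to prove these for the free measure of (8). In (C2) the box used is $I\times[0,2t]$.

The Jordan–Wigner transformation [16] turns (8) into a chain of $n$ Majorana fermions with hoppings $f_1,g_1,\dots,f_m$. The fermion energies $\epsilon_1\le\dots\le\epsilon_m$ are the singular values of the bidiagonal matrix $M$ with diagonal $f_i$ and superdiagonal $g_i$. As in Ref. [10], we use the explicit inverse
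$$
|(M^{-1})_{ij}|=\frac{g_i\cdots g_{j-1}}{f_i\cdots f_j}\qquad(i\le j). \tag{10}
$$
Every entry is at most $e^{h+E}$, and the corner entry is at least $e^{h-E}$. Deleting the first column and the last row of $M$ leaves a bidiagonal matrix whose inverse has entries at most $e^{\rho+E}$. By interlacing, its smallest singular value is at most $\epsilon_2$. Thus
$$
\epsilon_1\le e^{E-h},\qquad \sum_k\epsilon_k^{-2}\le m^2e^{2h+2E},\qquad \epsilon_2\ge \frac{e^{-\rho-E}}{m}. \tag{11}
$$

We begin with (C1), which is trivial for $m=1$. In the ground state $|0\rangle$, the correlation of $Z_1$ and $Z_m$ is that of the two end Majoranas. Up to a sign, this is the corner entry of the sign function of the $n\times n$ hopping matrix. Writing the sign function as an integral of the resolvent gives
$$
\langle0|Z_1Z_m|0\rangle=\frac2\pi\int_0^\infty \frac{\prod_i f_i\prod_i g_i}{\prod_k(\omega^2+\epsilon_k^2)}\,d\omega
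\ \ge\ \frac2\pi e^{h-E}\int_0^\infty e^{-\omega^2\sum_k\epsilon_k^{-2}}d\omega\ \ge\ 2p. \tag{12}
$$
We used $\prod_k\epsilon_k=\prod_if_i$ and (11).

The ground state is positive in the $Z$ basis, so $\langle+|0\rangle\ge2^{-m/2}$. Both states have even fermion parity, and even excitations cost more than $\epsilon_2$. Hence $e^{-\tau H_I}|+\rangle$ is proportional to $|0\rangle+|\chi\rangle$, with $\|\chi\|\le2^{m/2}e^{-n^2-2E}$. Replacing $|0\rangle$ by this state changes (12) by at most $4\|\chi\|\le p$, which proves (C1).

For (C2) and (C3), consider a box of duration $T$ with free sides. Let $P_1(T)$ be the probability of a vertical crossing when the top and bottom are wired into a single cluster. Let $P_2(T)$ be the same probability when they are wired separately, so that $P_2=P_1/(2-P_1)$.

Now $P_2$ is the ratio of the odd and even parity parts of $\langle\uparrow|e^{-TH_I}|\uparrow\rangle$, where $|\uparrow\rangle$ has every $Z_i=1$. The lowest state of each parity is positive in the $X$ basis, and so overlaps $|\uparrow\rangle$. Therefore $P_2$ and $P_1$ decay at the rate $\epsilon_1$. Comparing boundary conditions slab by slab gives $P_1(jT)\le P_1(T)^j$. Letting $j\to\infty$, we obtain
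$$
P_1(T)\ge e^{-\epsilon_1T},\qquad P_2(T)\ge 2P_1(T)-1\ge1-2\epsilon_1T. \tag{13}
$$
Wiring the $n$ points on the top and bottom changes relative weights by a factor of at most $2^n$. This gives (C3).

For (C2), repeated use of (C1) gives horizontal crossings of $I\times[0,s]$ and $I\times[t,2t]$, except with probability $2(1-p)^{\lfloor s/2\tau\rfloor}$. Condition on the highest and the lowest horizontal crossing. The region between them is wired along each, so they are connected with probability at least $P_2(2t)$. Any such connection crosses $I\times[s,t]$.

Finally we prove (C4). Let $\eta=\sum_i\phi_iX_1\cdots X_{i-1}Z_i$ be the Majorana operator of the lowest mode, where $\phi$ is a normalized singular vector of $M$. Conjugation by $\eta$ reverses the occupation of this mode and leaves the other modes alone. Hence
$$
\langle+|\eta\, e^{-tH_I}\eta|+\rangle\ge e^{-\epsilon_1t}\langle+|e^{-tH_I}|+\rangle. \tag{14}
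$$
The strings of $X$ act trivially on $|+\rangle$. The ratio of the two matrix elements is therefore a sum of top-to-bottom connection probabilities with coefficients $\phi_i\phi_j$. It is at most $(\sum_i|\phi_i|)^2$ times the probability of a vertical crossing.

For $E=0$, each entry (10) equals $\exp(h-|V(x)-V(a)|-|V(y)-V(b)|)$ for a different pair of sites $x<y$. The singular value equation then gives
$$
\sum_i|\phi_i|\le\epsilon_1\sum_{ij}|(M^{-1})_{ij}|\le S_aS_b,
$$
and (C4) follows.

## V. Extrema of the random walk

We now fix a large length $\ell$. The walk varies by about $\ell^\psi$ on this scale, where $\psi=1/2$ in case 1 and $\psi=1/\mu$ in case 2. We will compare heights with a margin
$$
G=\ell^{1/4}\ \ \text{(case 1)},\qquad G=\ell^{(1+\psi)/2}\ \ \text{(case 2)}. \tag{15}
$$
In both cases $G=\ell^{\psi-\kappa}$ with $\kappa>0$.

Let $\theta>0$ be sufficiently small, depending only on $\psi$, and let $\Lambda=[-\ell^{1+3\theta},\ell^{1+3\theta}]$. We call an event *overwhelmingly likely* if its failure probability decays faster than every power of $\ell$. For each fixed $\gamma\in[1-10\theta,1+\theta]$, the walk has the following properties.

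**(W1)** The mean density of $\ell^{\gamma\psi}$-extrema is at most $C\ell^{-\gamma}$. It is overwhelmingly likely that $\Lambda$ contains at most $\ell^{1+4\theta-\gamma}$ of them, and that every interval of length $\ell^{\gamma+\theta}$ in $\Lambda$ contains both a rise and a fall larger than $2\ell^{\gamma\psi}$.

**(W2)** With probability $1-O(\ell^{-\theta})$, the values of $V$ at any two $\ell^{(1-10\theta)\psi}$-maxima in $\Lambda$ differ by more than $G$. The same holds for the minima.

**(W3)** In case 1 it is overwhelmingly likely that $V$ varies by at most $\ell^{\gamma/2+\theta}$ on every interval of length $\ell^{\gamma+\theta}$ in $\Lambda$, and that $S_a,S_b\le C(\ln\ell)^4$ for every segment $[a,b]$ in $\Lambda$.

To prove these we start from
$$
\mathrm{Prob}(V\text{ varies by }\Gamma\text{ or more in }v\text{ steps})\le Cv\,\Gamma^{-1/\psi}. \tag{16}
$$
In case 1 this follows from Kolmogorov's inequality, since the sum of two successive steps is symmetric. In case 2 it follows from Markov's inequality applied to $\sum_x\min(\zeta_x,\Gamma)$.

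For (W1), put $\Gamma=\ell^{\gamma\psi}$ and mark the successive sites at which $V$ has moved by $\Gamma/2$ since the previous mark. Every $\Gamma$-segment contains a mark. By (16), each spacing between marks exceeds $c\ell^\gamma$ with conditional probability at least $1/2$. This gives both bounds on the number of extrema.

Next, an interval of length $\ell^\gamma$ contains a rise larger than $2\Gamma$ with probability at least $c$, and likewise a fall. This follows from the central limit theorem in case 1 and from a single large step in case 2. An interval of length $\ell^{\gamma+\theta}$ offers $\ell^\theta$ independent trials, which completes (W1).

For (W2), put $\Gamma=\ell^{(1-10\theta)\psi}$ and divide $\Lambda$ into $O(\ell^{27\theta})$ pieces of even length $v\simeq\ell^{1-24\theta}$. By (16) and the Markov property, two given adjacent pieces contain two successive variations of size $\Gamma$ with probability $O(\ell^{-28\theta})$. With probability $1-O(\ell^{-\theta})$ this happens nowhere. Each $\Gamma$-maximum is then the largest value of $V$ in its own piece, and any two of them are separated by a whole piece.

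The difference between the maxima of two such pieces is the increment of $V$ over an intervening piece, plus an independent term. The characteristic function of two steps is at most $\exp(-c|q|^{1/\psi})$ for small $q$. Esseen's inequality [17] therefore bounds the probability that the increment falls in a given interval of length $2G$ by
$$
CG\int_{|q|\le1/G}e^{-cv|q|^{1/\psi}}dq\le CGv^{-\psi}.
$$
The sum over pairs of pieces is $O(\ell^{54\theta+24\theta\psi-\kappa})$, which proves (W2).

The first part of (W3) is the Chernoff bound. For the second, put $K=2\ln\ell$ and follow the walk from a site $a$ until it first crosses the level $V(a)$. Whenever it is within $K$ of that level, it crosses during the next $K^2$ steps with probability at least $c$. It therefore spends at most $K^2(\ln\ell)^2$ steps this close, except with probability $e^{-c(\ln\ell)^2}$. The other sites of $\Lambda$ contribute less than one to $S_a$. The same argument, run backward, bounds $S_b$.

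We will also need levels that are not close to any height. Call $\Gamma\in[\ell^{\gamma\psi},2\ell^{\gamma\psi}]$ *clear* if no difference of $V$ between two $\ell^{\gamma\psi}$-extrema in $\Lambda$ lies in $[\Gamma,\Gamma+G]$. Under (W1) there are at most $\ell^{28\theta}$ such differences. Since $\ell^{28\theta}G\ll\ell^{\gamma\psi}$, a clear level exists. At a clear level every $\Gamma$-segment in $\Lambda$ has height at least $\Gamma+G$ and length at most $\ell^{\gamma+\theta}$.

## VI. Valence-bond locking

Suppose that the chain contains $\Lambda$. Let $A$ and $A'$ be intervals in $[-2\ell,2\ell]$ at a distance of at least $\ell$. Let $Q$ be the number of valence bonds between them, and $Q^{\rm RG}$ the number of RSRG bonds between them. We will show that
$$
\overline{\big\langle(Q-Q^{\rm RG})^2\big\rangle}\le C\ell^{-c}. \tag{17}
$$

The argument uses three kinds of paths. Write $D(\rho)$ for the range of depths $[e^{\rho+G/3},2e^{\rho+G/3}]$.

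* Consider a row of at most $\ell^{14\theta}$ adjacent segments in $\Lambda$, each of roughness at most $\rho$. A *seal* at level $\rho$ consists of one path in each box $I\times D(\rho)$, joining the end columns of $I$, with all the endpoints at one common depth. A curve can cross a seal only at the single point where two of its paths meet.
* A *spine* of a segment with $h\ge\rho+G$ is a vertical crossing from depth $e^{\rho+G/3}$ to depth $e^{h-G/3}$.
* An *anchor* at level $\Gamma$, for a segment with $h\ge\Gamma+G$, is a vertical crossing from the top to depth $2e^{\Gamma+G/3}$.

Along a row, the values of $E$ add up to zero in case 1 and to $O(\ell^{1+3\theta})$ in case 2. The values of $\ln 2n$ add up to $O(\ell^{14\theta}\ln\ell)$. Both sums are $o(G)$. By (C1), one attempt at a seal then succeeds with probability at least $e^{-o(G)}$, and $D(\rho)$ has room for $e^{G/3-o(G)}$ disjoint attempts. A seal is therefore overwhelmingly likely.

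By (C2), so is a spine, and by (C3), so is an anchor in case 2. In case 1, (C4) and (W3) give each anchor a probability of at least $(\ln\ell)^{-17}$, whatever happens in the other segments.

*A bound on $Q$.* Take a clear level $\Gamma$ for $\gamma=1-2\theta$. There are at most $\ell^{6\theta}$ extrema at this level in $\Lambda$, and every interval of length $\ell$ contains at least $\ell^\theta-2$ segments. It is overwhelmingly likely that some segment between $A$ and $A'$ has an anchor, that some segment on the other side of $A$ has one, and that the row from one to the other has a seal at level $\Gamma$.

These paths enclose $A$ and exclude $A'$. Each bond from $A$ to $A'$ must pass through a different junction of the seal, so $Q\le\ell^{6\theta}$. The same bound holds for $Q^{\rm RG}$, because by (W1) the ends of these RSRG bonds are $\Gamma$-extrema. We may take $\theta$ as small as we like in this step. Thus, for every $\varepsilon>0$, it is overwhelmingly likely that
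$$
Q,\ Q^{\rm RG}\le\ell^{\varepsilon}. \tag{18}
$$

*Choice of the couplings.* Now fix $\theta$. Let $\Gamma_1$ and $\Gamma_2$ be clear levels for $\gamma=1-10\theta$ and $\gamma=1-5\theta$. Put $\Gamma_3=\ell^{(1-2\theta)\psi}$ and $\Gamma_4=\ell^{(1+\theta)\psi}$. The $\Gamma_2$-segments have length at most $\delta=\ell^{1-4\theta}$.

Call the couplings *good* if the events in (W1)–(W3) hold for these four values of $\gamma$, no $\Gamma_4$-extremum lies in $[-3\ell,3\ell]$, and no $\Gamma_3$-extremum lies within $2\delta$ of an endpoint of $A$ or $A'$. By the density bound in (W1), the couplings are good with probability $1-O(\ell^{-\theta})$.

For good couplings a single $\Gamma_4$-segment $I_*\subset\Lambda$ contains $[-3\ell,3\ell]$. Consider the $\Gamma_1$-segments in $I_*$, and all the segments formed from them as the RSRG builds up $I_*$. There are $O(\ell^{14\theta})$ of these.

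The heights of two adjacent segments differ by the difference of two maxima or of two minima. By (W2), a merged segment of roughness $\rho$ therefore has children of height at least $\rho+G$. In particular, all the segments considered satisfy $h\ge\rho+G$.

*Connecting the paths.* It is overwhelmingly likely that each of these segments has a spine, and also a seal of its own at the level of its roughness $\rho$. The range $D(\rho)$ is spanned by its spine and by the spines of both its children. Its seal meets all three. By induction, the spine of a segment is connected to the spines of all its descendants.

It is also overwhelmingly likely that the spine of every $\Gamma_2$-segment is connected to the top within that segment. In case 2 the segment has an anchor at level $\Gamma_2$, which meets its seal.

In case 1, a merged height is at most the sum of the heights of the children. By (W3), a $\Gamma_1$-segment has height at most $\ell^{1/2-4\theta}$, whereas $\Gamma_2\ge\ell^{1/2-5\theta/2}$. Each $\Gamma_2$-segment therefore has at least $\ell^{3\theta/2}$ descendants which are $\Gamma_1$-segments. It is overwhelmingly likely that one of these has an anchor at level $\Gamma_1$, and this gives the connection.

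Finally, it is overwhelmingly likely that the whole row of $\Gamma_2$-segments in $I_*$ has a seal at level $\Gamma_2$. This seal meets each of their spines.

*Identifying the bonds.* Suppose that all these paths are present. Let $s_0<\dots<s_r$ be the $\Gamma_2$-extrema in $I_*$. Choose a point $x_j$ on the top of $[s_{j-1},s_j]$ which is connected to the spine of that segment.

There is a path from $x_j$ to $x_{j+1}$ that changes color only once, at the junction $s_j$ of the seal. At most one valence bond can cross it. Since $x_j$ and $x_{j+1}$ have different colors, an odd number of sites lies between them. Exactly one of these sites, which we call $m_j$, is therefore paired outside this interval. It satisfies $|m_j-s_j|\le\delta$.

Now let $(s_i,s_j)$ be an RSRG bond with $0<i<j<r$. The segments $[s_{i-1},s_i]$ and $[s_j,s_{j+1}]$ are descendants of the segment formed when this bond is decimated. Hence $x_i$ and $x_{j+1}$ are joined by a path of one color, and $m_i,\dots,m_j$ must be paired among themselves. By induction on the order of decimation, $m_{i+1},\dots,m_{j-1}$ are already paired with one another. It follows that *$m_i$ is paired with $m_j$*.

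Every bond from $A$ to $A'$ is of this form, because all other bonds with an end in $[-2\ell,2\ell]$ have length at most $2\delta$. By (W1), an RSRG bond longer than $\ell/2$ has $\Gamma_3$-extrema as its ends. For good couplings, moving these ends by $\delta$ does not move them into or out of $A$ or $A'$. Thus $Q=Q^{\rm RG}$.

We have shown that $Q\ne Q^{\rm RG}$ with total probability $O(\ell^{-\theta})$. Both counts are always at most $4\ell+1$. Together with (18) for $\varepsilon=\theta/4$, this proves (17).

*The infinite chain.* The first and last $\Gamma_2$-segments are descendants of $I_*$. A path of one color therefore joins $x_1$ to $x_r$ and encloses $[-2\ell,2\ell]$. Our bounds hold whatever the bars outside $I_*$ may be. They also hold for the smallest measure on $I_*$, in which the sides and bottom are free and the top is unchanged.

Couple the true measure monotonically to this smallest one, revealing first the cluster of the opposite color that is attached to the sides and bottom in the smaller configuration. This is the usual exploration of an outermost path [15]. If the enclosing path exists, the exploration stops on a path present in both configurations. Inside that path the two conditional distributions are identical.

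For good couplings, the distribution of the bonds with an end in $[-2\ell,2\ell]$ thus depends on the outside of $\Lambda$ by less than $1/\ell$ in total variation. The probabilities of couplings that are not good are summable over $\ell=2^j$. By the Borel–Cantelli lemma, the limit $N\to\infty$ exists almost surely, and all its bonds have finite length. Equation (17) passes to this limit.

*Summing over scales.* Consider the bonds $(x,y)$ with $x\le0<y\le L$. Group them according to $\ell<\max(1-x,y)\le2\ell$, with $\ell=1,2,4,\dots$, which leaves out only the bond $(0,1)$. Each group consists of two counts of the form $Q$:
$$
\begin{aligned}
&A=[1-2\ell,-\ell], && A'=[1,\min(2\ell,L)];\\
&A=[1-\ell,0], && A'=[\ell+1,\min(2\ell,L)].
\end{aligned}\tag{19}
$$
The other end of the block is treated in the same way. By (17) and the triangle inequality, the root mean square of $n_L-n_L^{\rm RG}$ is at most $2+C\sum_j2^{-cj/2}$. This proves (4).

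## VII. Valence-bond entanglement

By (4), $\overline{\langle n_L\rangle}$ and $\overline{n_L^{\rm RG}}$ differ by a bounded amount. It remains to estimate the latter.

In case 1, the Komlós–Major–Tusnády theorem [18] couples $V$ to a Brownian motion so that, with overwhelming likelihood, the two differ by less than $G/10$ on $\Lambda$. For good couplings, each $s_j$ then corresponds to a Brownian $(\Gamma_2+G/2)$-extremum within a distance $\delta$. The pairing is decided by comparing maxima with maxima and minima with minima, and by (W2) these comparisons agree for the two paths.

The Brownian count between $A$ and $A'$ therefore equals $Q^{\rm RG}$ with probability $1-O(\ell^{-\theta})$. It also satisfies (18), by the proof of (W1). The two means differ by $O(\ell^{-c})$, which is summable over scales.

For a Brownian motion of unit variance, the density of $\Gamma$-extrema is $\Gamma^{-2}$, and a $\Gamma$-segment of height exactly $\Gamma$ has mean length $\Gamma^2/3$ [3,13]. The mean number of bonds over a given point with height between $\Gamma$ and $\Gamma+d\Gamma$ is thus $d\Gamma/3\Gamma$, as found by Refael and Moore [5]. By translation and scale invariance, the density of bonds $(x,y)$ is then $\frac16(y-x)^{-2}$.

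Integrating this density over the regions (19) gives $\frac16\ln L+O(1)$ for each end of the block. This proves (6) in case 1. The valence-bond entanglement entropy of the random Ising chain is accordingly
$$
S_L^{\rm VB}=\overline{\langle n_L\rangle}\log_2d=\frac{\ln2}{6}\log_2L+O(1). \tag{20}
$$

In case 2, put $T=K\ell^\psi$ with $K$ a large constant, and divide $[-3\ell,3\ell]$ into six equal intervals. With probability at least $c$, the following three things happen together.

* The first and sixth intervals each contain a downward step larger than $10T$.
* The second and fifth each contain an upward step between $T$ and $2T$.
* All the other $\zeta_x$ in $[-3\ell,3\ell]$ add up to less than $T/10$.

The minimum between the first two large steps is then paired with the maximum between the last two. This bond passes over the origin and has length between $2\ell$ and $6\ell$. Summing over $\ell=4^j\le L/3$ proves (6) in case 2.

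## VIII. Valence-bond fluctuations

Because $n_L^{\rm RG}$ depends only on the couplings, subtracting it does not change the variance in (2). Equation (4) therefore gives $\sigma_L^2\le C$ at once.

To show convergence, let $R$ be a power of two with $R\le\sqrt L$. Let $q_0$ count the bonds which pass over the left end of the block and have both ends within $R$ of it. Define $q_L$ in the same way at the right end. The two counts have the same disorder-averaged variance $v_R$.

The square root of the averaged variance obeys the triangle inequality. Applying (17) to the scales larger than $R$ shows that $v_R=v_\infty+O(R^{-c})$ for a finite $v_\infty$, and that
$$
\sigma_L^2=2v_\infty+2\,\overline{\langle q_0q_L\rangle-\langle q_0\rangle\langle q_L\rangle}+O(R^{-c}). \tag{21}
$$

Now use the enclosing paths of Sec. VI with $\ell\simeq\sqrt L$ at both ends of the block. The two windows $\Lambda$ are disjoint. When the path at the right end is present, $q_L$ is determined by the bars in its window. Conditioning on those bars changes the distribution of $q_0$ by $O(1/\ell)$, provided the couplings are good.

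Since $q_0,q_L\le R$, the averaged covariance in (21) is $O(R^2L^{-\theta/2})$. Choosing $R\simeq L^{\theta/8}$ proves (5), with $\sigma_\infty^2=2v_\infty$. The saturation value is thus the sum of two equal contributions, one from each end of the block.

## IX. Crossover length scale

Our constants are not uniform in the disorder strength $u$, so the proof does not determine the length $\xi\sim u^{-\eta}$ at which saturation sets in. We add a scaling argument for $\eta$. It is not a proof, and nothing above depends on it.

Reference [6] compared its data with predictions obtained from Luttinger liquids, which were available only for $k=2$ and $k\to\infty$. The Harris argument behind those predictions [19] requires only the dimension of the dimerization operator. For the models (1) this is the thermal operator of the $d^2$-state Potts model [20], with dimension $x_k=(k+4)/(2k+2)$.

A region of length $\ell$ has a typical dimerization $u\ell^{-1/2}$, whose effect on that scale is $u\ell^{3/2-x_k}$. Setting this equal to one gives
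$$
\eta=\frac{2(k+1)}{2k-1}, \tag{22}
$$
up to a logarithmic correction to $\xi$ for $k\to\infty$. The values $2$, $8/5$ and $1$ for $k=2$, $3$ and $\infty$ may be compared with the fitted values $1.8$, $1.55$ and $1$ of Ref. [6].

## X. Conclusions

We have proved that the long valence bonds of the exact ground state follow the RSRG pattern, with errors that are summable over length scales. For the Ising chain this establishes the saturation observed by Tran and Bonesteel, for every disorder strength and in the infinite system, together with the coefficient of the logarithm in the valence-bond entanglement. For the Heisenberg and anyon chains it establishes a random singlet phase when the disorder has a Lévy tail of index $\mu<1$.

For $d\ne\sqrt2$ we have not treated narrower distributions, which include the flat distribution simulated in Ref. [6]. The comparison with the Ising chain costs an error (9) proportional to the length of a segment. This is negligible when $\psi>1$, but not when $\psi=1/2$. We expect that removing the restriction will require replacing (3) by a walk whose steps are themselves renormalized.
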